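\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ex}[theorem]{Example}
\newcommand{\D}{\mathscr{D}_\mu}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\title{Open sets of volume-preserving diffeomorphisms\\ without shortest paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every compact orientable Riemannian three-manifold there is an open set of volume-preserving diffeomorphisms which are isotopic to the identity but are not joined to it by any shortest path of the $L^2$ metric. In sufficiently high Sobolev classes this open set can be taken dense for the uniform topology.
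\end{abstract}

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $n$ with volume form $\mu$ and a smooth, possibly empty, boundary. For $s>n/2+1$ we write $\D^s$ for the component of the identity $e$ in the group of volume-preserving diffeomorphisms of Sobolev class $H^s$. By a \emph{path} we mean a piecewise $C^1$ curve $\eta(t)$ in this Hilbert manifold. Its velocity field is $u=\dot\eta\circ\eta^{-1}$ and its action is
\begin{equation}
A(\eta)=\frac12\int\|u(t)\|_{L^2}^2\,dt .
\end{equation}
A \emph{shortest path} minimizes the action among all paths with the same time interval and endpoints. The distance $d(f,g)$ is the infimum of $\sqrt{2A}$ over paths from $f$ to $g$ defined on $[0,1]$.

Arnold \cite{Arnold} observed that the critical points of $A$, that is, the geodesics of the $L^2$ metric, are the motions of an ideal fluid in $M$. Their velocity fields solve the Euler equations
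\begin{equation}\label{eq:euler}
\partial_tu+\nabla_uu=-\nabla p,\qquad \diver u=0,\qquad u \text{ tangent to }\partial M .
\end{equation}
The variational two-point problem asks whether a given configuration $f$ can be joined to $e$ by a shortest path. It is the hydrodynamical counterpart of the Hopf--Rinow theorem; see the survey \cite{KMS}.

For targets near $e$ the answer is positive. Ebin and Marsden \cite{EM} showed that the exponential map covers an $H^s$ neighbourhood of $e$. The resulting geodesics are shortest paths in convex domains, by a criterion of Brenier \cite{Brenier}, and on flat tori, by recent work of Drivas, Heslin and Misio{\l}ek \cite{DHM}. In the large the answer is negative, since Shnirelman \cite{Sh85} found a diffeomorphism of the three-dimensional cube which is not reached by any shortest path. This led to the theory of generalized flows \cite{Brenier,Sh94,AF}, in which minimizers exist but particles are allowed to split.

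Shnirelman's example is very special. It has the form $(g(x_1,x_2),x_3)$, and the proof rescales the third variable; see \cite[\S1.3]{AFnotes}. The argument gives no information about nearby targets, and it depends on the product structure of the metric. On the other hand, Ekeland \cite{Ekeland} proved that in a complete Hilbert manifold with a strong Riemannian metric the points reached by shortest paths form a residual set, even though some points may not be reached. One may therefore ask whether the fluid problem is also solvable for a generic target, or at least for a dense set of targets, and whether there is a three-dimensional geometry in which it is always solvable. To our knowledge these questions have remained open.

We answer them in the negative. We assume that $M$ is parallelizable. This covers all orientable three-manifolds, as well as tori and smooth Euclidean domains of any dimension. Let $\mathcal N^s$ be the set of those $f\in\D^s$ which are not joined to $e$ by a shortest path in $\D^s$.

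\begin{theorem}\label{thm:main}
Let $M$ be parallelizable of dimension $n\ge3$, with an arbitrary Riemannian metric, and let $s>n/2+1$.
\begin{enumerate}
\item[(i)] Let $\sigma\ge s$, $\sigma>n/2+3$ and $1\le r<\infty$. Every ball in $M$ supports smooth diffeomorphisms $h\in\D^s$, arbitrarily close to $e$ in $W^{1,r}$, such that $\mathcal N^s$ contains a neighbourhood of $h$ in $\D^\sigma$.
\item[(ii)] If $s>n/2+3$, then the interior of $\mathcal N^s$ in the $H^s$ topology is dense in $\D^s$ for the uniform topology.
\end{enumerate}
\end{theorem}

By (i), for every $s>n/2+1$ there is a $C^\infty$-open set of smooth targets without shortest paths. Moreover, the $H^s$ neighbourhood in the local results above cannot be replaced by a $W^{1,r}$ neighbourhood. The theorem concerns minimizers only, and we do not decide whether these targets are reached by longer geodesics.

Section~\ref{sec:setup} fixes the notation, and the proof occupies Sections~\ref{sec:layer}--\ref{sec:twist}. The obstruction comes from Dirac's belt trick. Rotate a ball through $2\pi$ and absorb the rotation in a thin shell around it. The resulting map is the identity off the shell and is very close to $e$ in the distance $d$. Yet along any isotopy the frames carried by the particles make an odd number of full turns on one side of the shell. We show that a shortest path of small energy cannot do this. The index form of every particle is nonnegative, while an integral of these forms is bounded by the energy alone, and together these facts prevent most frames from turning.

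\section{The setup: particle trajectories and lifts of the derivative}\label{sec:setup}

We begin with some standard facts; see \cite{EM}. The distance $d$ is right-invariant and continuous on $\D^s$, and $d(\Phi f,\Phi g)\le\|D\Phi\|_\infty d(f,g)$ for smooth $\Phi\in\D^s$. By the first variation formula a shortest path solves \eqref{eq:euler}. Its velocity $u$ and pressure gradient $\nabla p$ are continuous in time with values in $H^s\subset C^1$, and $\|u(t)\|_{L^2}$ is constant. We will also use the following theorem of Shnirelman \cite{Sh85,Sh94}; see \cite{SZ} for the sharp exponent.

\begin{proposition}\label{prop:Sh}
There are $C,\alpha>0$ with the following property. If $g$ is a smooth volume-preserving diffeomorphism of the cube $[-1,1]^3$ isotopic to $e$, then the infimum of the $L^2$ lengths of smooth volume-preserving isotopies of the cube from $e$ to $g$ is at most $C\|g-e\|_{L^2}^\alpha$.
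\end{proposition}

Let $\eta$ be a geodesic on $[0,T]$ with $\eta(0)=e$, and let $a$ be an interior point of $M$. The trajectory $\gamma(t)=\eta(t,a)$ obeys Newton's law with potential $p$. Its \emph{index form} is
\[
I_a(V,W)=\int_0^T\big(\langle V',W'\rangle-\langle R(V,\dot\gamma)\dot\gamma,W\rangle-\nabla^2p(V,W)\big)\,dt .
\]
Here $V$ and $W$ are $H^1$ fields along $\gamma$, the prime is the covariant derivative, and $R$ is the curvature of $M$. We write $I_a(V)=I_a(V,V)$. Differentiating Newton's law in $a$ shows that $J(t)=D\eta(t,a)w$ is a Jacobi field for every $w\in T_aM$. Since $J'=\nabla_Ju$, we have
\begin{equation}\label{eq:jacobi}
I_a(J,W)=\big[\langle\nabla_Ju,W\rangle\big]_{t=0}^{t=T}.
\end{equation}

Next, let $X=(X_1,\dots,X_n)$ be any $C^1$ frame along $\gamma$, and write $Xy=\sum_jy_jX_j$. Set
\[
G_{ij}=\langle X_i,X_j\rangle,\qquad \Omega_{ij}=\langle X_i,X_j'\rangle-\langle X_j,X_i'\rangle,\qquad \rho(Y)=\sum_jI_a(X_j,XY_j),
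\]
where $Y$ is a matrix function of class $H^1_0(0,T)$ with columns $Y_j$. Expanding both sides gives, for $y\in H^1_0((0,T),\R^n)$,
\begin{equation}\label{eq:frame}
I_a(Xy)=q(y)+\rho(yy^{\mathsf T}),\qquad q(y)=\int_0^T\big(\dot y\cdot G\dot y+\dot y\cdot\Omega y\big)\,dt .
\end{equation}
If the $X_j$ are Jacobi fields, then $\rho=0$ and $\Omega$ is constant.

Finally, fix a global orthonormal frame $e_1,\dots,e_n$ of $M$. It turns the derivative of $f\in\D^s$ into a continuous map $Df\colon M\to GL^+(n)$. The universal cover of $GL^+(n)$ has two sheets because $n\ge3$, and we denote the kernel of the covering by $\{\pm1\}$. A path $\eta$ from $e$ to $f$ determines a continuous lift $[\eta]$ of $Df$ to this cover, obtained by lifting $t\mapsto D\eta(t,a)$ from the unit element. Since $M$ is connected,
\begin{equation}\label{eq:lift}
[\eta]=\pm[\tilde\eta]\quad\text{for any two paths $\eta,\tilde\eta$ from $e$ to $f$, with one sign on all of $M$.}
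\end{equation}
Lifts of this kind are used in topology to detect sphere twists; see for example \cite{BBP}.

\section{Proof of Theorem 1: Variations in a Thin Layer}\label{sec:layer}

The purpose of this section is to prove the following.

\begin{proposition}\label{prop:index}
If $\eta$ is a shortest path on $[0,T]$ with $\eta(0)=e$, then $I_a(V)\ge0$ for every interior point $a$ and every $V$ vanishing at $t=0$ and $t=T$.
\end{proposition}

For generalized minimizers in flat geometry, the minimality of particle paths is a theorem of Ambrosio and Figalli \cite{AF}. In the cube it is linked to the classical problem by Shnirelman's approximation theorem \cite{Sh94}. Pointwise forms of this type also appear in Preston's work on conjugate points \cite{Preston}. Since we need an arbitrary metric, we give a direct proof. Like the constructions in \cite{Sh85,Brenier10}, it exploits the low cost of motion across a thin layer.

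For a $C^1$ loop $b\colon[0,T]\to M$ define
\begin{equation}\label{eq:S}
S(b)=\frac12\int_0^T|D\eta(t,b)\dot b|^2\,dt+\oint_bu(0)^\flat .
\end{equation}
The function $S$ is continuous in the $C^1$ topology, and $|S(b)|\le C\|\dot b\|_\infty^2$ for short loops by Stokes' theorem. Newton's law gives Weber's formula $\eta(t)^*u(t)^\flat=u(0)^\flat+d\int_0^t(\frac12|u|^2-p)\circ\eta\,d\tau$. It implies that $S(b)$ is the difference between the values of $\int(\frac12|\dot\gamma|^2-p(t,\gamma))\,dt$ on the curves $\eta(t,b(t))$ and $\eta(t,b(0))$.

Now let $\xi(t)$ be a smooth loop of volume-preserving diffeomorphisms based at $e$. When we integrate over all particles the pressure terms cancel, so that
\begin{equation}\label{eq:loop}
\int_MS\big(\xi(\cdot,a)\big)\,d\mu(a)=A(\eta\xi)-A(\eta)\ge0 .
\end{equation}
The inequality needs a word of justification, since $\eta\xi$ may fail to be $C^1$ in $\D^s$. Approximate $u$ in $C([0,T];H^s)$ by smooth velocity fields $u_k$ with flows $\eta_k$, and put $\zeta_k=\eta_k\xi\eta_k^{-1}$. Then $\zeta_k\eta$ is a path with the same endpoints as $\eta$. If $w$ is the velocity of $\xi$, the velocity of $\zeta_k\eta$ is $u_k+\eta_{k*}w+\zeta_{k*}(u-u_k)$. This converges uniformly to the velocity $u+\eta_*w$ of $\eta\xi$.

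\begin{lemma}\label{lem:layer}
Let $(x,z)\in P\times(-\ell,\ell)$ be coordinates in the interior of $M$ with $\mu=dx\,dz$, where $P\subset\R^{n-1}$ is an open cube. Then $S(b)\ge0$ for every smooth loop $b$ in $P\times\{0\}$.
\end{lemma}

\begin{proof}
Choose $\kappa\in C_c^\infty(P)$ equal to $1$ on the convex hull of $b$. Let $\varphi^\lambda_t$ be the time-$\lambda$ flow on $P$ of the field $\kappa(x)(b(t)-b(0))$. Then $\varphi_0^\lambda=\varphi_T^\lambda=\mathrm{id}$ and $\varphi^1_t(b(0))=b(t)$. Given $\theta\in C_c^\infty(\R;[0,1])$ and a smooth function $H>0$ on $\overline P$, define for small $\delta>0$
\[
\psi_t\big(x,\delta H(x)\zeta\big)=\big(x',\delta H(x')\zeta\big),\qquad x'=\varphi_t^{\theta(\zeta)}(x).
\]
This is a compactly supported loop of diffeomorphisms, equal to the identity outside a layer $|z|\le C\delta$. It pushes $dx\,dz$ forward to $\varrho(t,x,z/\delta)\,dx\,dz$. The function $\varrho$ is smooth, positive and independent of $\delta$, and it equals $1$ outside a compact set and at $t=0,T$.

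We restore the volume form in two steps. Put
\[
F(t,x,w)=\int_{-\infty}^w\big(\varrho(t,x,w')-1\big)\,dw',\qquad m(t,x)=F(t,x,+\infty),
\]
so that $\int_Pm\,dx=0$. Fix $\beta\in C_c^\infty(-\ell,\ell)$ with integral $1$. Define $\nu_t(x,z)=(x,Z)$ by
\begin{equation}\label{eq:nu}
Z+\delta m(t,x)\int_{-\infty}^Z\beta=z+\delta F(t,x,z/\delta).
\end{equation}
For small $\delta$ this is a compactly supported loop of diffeomorphisms, and $\nu_t\psi_t$ pushes $dx\,dz$ to $(1+\delta m\beta)\,dx\,dz$.

For the second step write $m=\diver_xW$, where $W$ is smooth, compactly supported in $P$ and zero at $t=0,T$. Following Moser \cite{Moser}, let $\chi_t$ be the time-one map of the $\tau$-dependent field $\delta\beta W/(1+(1-\tau)\delta m\beta)$. It pushes $(1+\delta m\beta)\,dx\,dz$ to $dx\,dz$, and it differs from the identity by $O(\delta)$ in the $C^1$ norm in space and time. Thus $\xi=\chi\nu\psi$ is a smooth volume-preserving loop, which we extend to $M$ by the identity.

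Along every trajectory of $\psi$ the time derivatives of $x$ and $z/\delta$ are bounded. Differentiating \eqref{eq:nu}, we see that the trajectories of $\xi$ and $\psi$ differ by $O(\delta)$ in $C^1([0,T])$, uniformly over all particles. Hence the particles outside the layer contribute $O(\delta^2)$ to \eqref{eq:loop}. Inside the layer we have $\mu=\delta H\,dx\,d\zeta$. Dividing \eqref{eq:loop} by $\delta$ and letting $\delta\to0$ gives
\[
\int_\R\int_PH(x)\,S\big(\varphi^{\theta(\zeta)}_\cdot(x),0\big)\,dx\,d\zeta\ge0 .
\]
Now let $\theta$ tend to the indicator function of $[0,1]$. Since $H>0$ is arbitrary, we obtain $S(\varphi^1_\cdot(x),0)\ge0$ for every $x$. The choice $x=b(0)$ proves the lemma.
\end{proof}

A knotted loop in $\R^3$ does not lie in a coordinate plane of any such chart. The next lemma shows that knotted loops are not needed. Call a closed curve in $\R^n$ \emph{flat} if some diffeomorphism of $\R^n$ carries it into a hyperplane.

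\begin{lemma}\label{lem:flat}
Let $q$ be given by \eqref{eq:frame}, with $G$ continuous and positive definite and $\Omega$ constant and skew. If $q$ takes a negative value on $H^1_0$, then it is negative on some smooth flat loop based at $0$.
\end{lemma}

\begin{proof}
Adding a constant to a loop does not change $q$, so we work with maps of the circle $\R/T\mathbb Z$ modulo constants. We may replace $G$ by a larger smooth periodic matrix function for which $q$ still takes a negative value. For $0\le\tau\le1$ put $G_\tau=(1-\tau)G+\tau\Id$ and
\[
\Lambda(\tau)=\max_{y\ne0}\frac{-\int\dot y\cdot\Omega y\,dt}{\int\dot y\cdot G_\tau\dot y\,dt}.
\]
The maximum is attained because the numerator is weakly continuous. The function $\Lambda$ is positive and continuous, and $\Lambda(0)>1$. It suffices to show that the maximizers for $\tau=0$ are flat.

The maximizers are the nonconstant periodic solutions of $\Lambda G_\tau\dot y+\Omega y=\text{const}$. They are smooth, and $G_\tau\dot y$ solves a homogeneous linear equation, so $\dot y$ never vanishes. They are also injective. Indeed, a double point would split $y$ into two loops, each constant while the other is traversed. Both integrals in the quotient are additive under this splitting, so both loops would be maximizers. This is impossible, since their derivatives vanish on an interval.

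By isotopy extension, flatness is locally constant on the space of smooth embedded closed curves with the $C^1$ topology. For fixed $\tau$ the normalized maximizers form a sphere, which is connected up to $y\mapsto-y$. So either all of them are flat or none is. As $\tau$ ranges over $[0,1]$, the normalized maximizers form a compact set in $C^1$. Each of the two alternatives therefore holds on a closed set of $\tau$.

At $\tau=1$ both integrals are diagonal in Fourier modes, and the largest quotient in the $k$th mode is proportional to $1/|k|$. The maximizers then consist of the first harmonic and are plane curves. By connectedness of $[0,1]$ they are flat for every $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
Take coordinates centred at $a$ and the frame $X_j=D\eta(t,a)\partial_j$. Then $I_a(Xy)=q(y)$, and $\Omega_{ij}=\partial_ju_i-\partial_iu_j$ evaluated at $(0,a)$, where the $u_i$ are the components of $u^\flat$. From \eqref{eq:S} we get
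\[
S(\varepsilon y)=\tfrac12\varepsilon^2q(y)+o(\varepsilon^2)
\]
for each smooth loop $y$ based at $0$. If the proposition fails, Lemma~\ref{lem:flat} gives a loop $y$ with $q(y)<0$ and a diffeomorphism $\Theta$ of $\R^n$ such that $y$ lies in $\Theta(P\times\{0\})$ for some cube $P$. For small $\varepsilon$, use $\varepsilon\Theta(x,z)$ as a chart near $\overline P\times\{0\}$. Replacing $z$ by the integral from $0$ to $z$ of the volume density, we may assume that $\mu=dx\,dz$. Lemma~\ref{lem:layer} now gives $S(\varepsilon y)\ge0$ for all small $\varepsilon$, a contradiction.
\end{proof}

\section{Proof of Theorem 1: Estimates for the Deformation}\label{sec:est}

From now on $\eta$ is a shortest path from $e$ to $f$ on $[0,1]$. We compare $D\eta$ with a given frame, first along one trajectory. No bound on the pressure is required.

\begin{lemma}\label{lem:point}
Let $G_0$ be a continuous positive definite matrix function and $\Omega_0$ a constant skew matrix. Suppose that their form $q_0$ satisfies $q_0(y)\ge c\|\dot y\|_{L^2}^2$ on $H^1_0(0,1)$ for some $c>0$. Then for every $\varepsilon>0$ there is $\delta>0$, depending only on $\varepsilon$, $G_0$ and $\Omega_0$, with the following property. Let $X$ be a $C^1$ frame along the trajectory of an interior point $a$, such that $J_j=D\eta(t,a)X_j(0)$ agrees with $X_j$ at $t=1$. Put $\iota=\sum_jI_a(X_j-J_j)$. If
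\[
\|G-G_0\|_{L^\infty}+\|\Omega-\Omega_0\|_{L^2}+\iota<\delta,
\]
then $J=X\Gamma$ for a matrix function $\Gamma$ with $\|\Gamma-\Id\|_{L^\infty}<\varepsilon$.
\end{lemma}

\begin{proof}
For small $\delta$ we have $\frac c2\|\dot y\|_{L^2}^2\le q(y)\le C\|\dot y\|_{L^2}^2$. Let $\|\rho\|$ be the norm of $\rho$ with respect to $\|\dot Y\|_{L^2}$, which is finite. Since $\|y\|_{L^\infty}\le\|\dot y\|_{L^2}$, formula \eqref{eq:frame} gives
\begin{equation}\label{eq:twosided}
\big(\tfrac c2-2\|\rho\|\big)\|\dot y\|_{L^2}^2\le I_a(Xy)\le\big(C+2\|\rho\|\big)\|\dot y\|_{L^2}^2 .
\end{equation}
By \eqref{eq:jacobi} we have $\rho(Y)=\sum_jI_a(X_j-J_j,XY_j)$. All the fields in this sum vanish at both ends. By Proposition~\ref{prop:index} we may therefore apply the Cauchy--Schwarz inequality to $I_a$, and we find
\[
\|\rho\|^2\le\iota\,(C+2\|\rho\|).
\]
Hence $\|\rho\|\le c/8$ if $\delta$ is small. Applying the lower bound in \eqref{eq:twosided} to the columns of $\Id-\Gamma$ gives $\|\dot\Gamma\|_{L^2}^2\le4\iota/c$. Since $\Gamma(0)=\Id$, the lemma follows.
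\end{proof}

To control $\iota$ we integrate over all particles, in the spirit of E.~Hopf's argument for surfaces without conjugate points \cite{Hopf}. Fix $\sigma>n/2+3$. Let $\mathcal X$ be the space of vector fields $X(t,x)$ compactly supported in the interior of $M$, with the norm of $C([0,1];H^{\sigma-1})\cap C^1([0,1];C^0)$. For $X\in\mathcal X$ let $\nabla F$ be the gradient part of $\diver(X\otimes X)$ in the Hodge decomposition, and put
\begin{equation}\label{eq:E}
\begin{split}
\mathcal E(u,X)={}&\int_0^1\!\!\int_M\big(|\partial_tX+\nabla_uX|^2-\langle R(X,u)u,X\rangle+\nabla^2F(u,u)\big)\,d\mu\,dt\\
&+\Big[\int_M\langle u,\diver(X\otimes X)\rangle\,d\mu\Big]_{t=0}^{t=1}.
\end{split}
\end{equation}
Elliptic regularity gives $\|\nabla^2F\|_\infty\le C\|X\|_{H^{\sigma-1}}^2$. Thus $\mathcal E$ is a continuous polynomial on $C([0,1];L^2)\times\mathcal X$, and in particular it is Lipschitz on bounded sets.

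\begin{lemma}\label{lem:int}
Let $X\in\mathcal X$ satisfy $X(1)=f_*X(0)$, and put $Z_a(t)=X(t,\eta(t,a))-D\eta(t,a)X(0,a)$. Then
\[
\int_MI_a(Z_a)\,d\mu(a)=\mathcal E(u,X).
\]
\end{lemma}

\begin{proof}
The two terms of $Z_a$ agree at $t=0$ and $t=1$, so \eqref{eq:jacobi} gives $I_a(Z_a)=I_a(X)-[\langle\nabla_Xu,X\rangle]_0^1$. We integrate in $a$ and change variables by $\eta(t)$. After an integration by parts the last term becomes the second line of \eqref{eq:E}. For the pressure term we use \eqref{eq:euler} and the orthogonality of $\partial_tu$ to gradients:
\[
-\int_M\nabla^2p(X,X)\,d\mu=\int_M\langle\nabla p,\nabla F\rangle\,d\mu=-\int_M\langle\nabla_uu,\nabla F\rangle\,d\mu=\int_M\nabla^2F(u,u)\,d\mu .\qedhere
\]
\end{proof}

The following special case shows how the two lemmas will be combined.

\begin{ex}\upshape
Let $M$ be a Euclidean domain with its standard frame, and suppose that $f$ is the identity on the support of a cutoff function $\phi$. For $X_j=\phi e_j$ we have $\sum_j\diver(X_j\otimes X_j)=\nabla\phi^2$. This is a gradient, so the endpoint terms cancel and
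\[
\int_M\iota\,d\mu=\int_0^1\!\!\int_M\big(n|u\cdot\nabla\phi|^2+\nabla^2(\phi^2)(u,u)\big)\,d\mu\,dt\le C_\phi\,d(e,f)^2 .
\]
If $d(e,f)$ is small, then $\iota$ is small for most particles in the region where $\phi=1$. By Lemma~\ref{lem:point} the matrix $D\eta(t,a)$ of such a particle stays near $\Id$ at all times. In particular it cannot make a full turn.
\end{ex}

For part (ii) of the theorem we must replace the state of rest by an arbitrary shortest path. This requires one more estimate.

\begin{lemma}\label{lem:conv}
Let $\eta_0$ be a shortest path from $e$ on $[0,T]$ with $T>1$. Let $v$ be its velocity and $f_0=\eta_0(1)$. If $\eta_k$ are shortest paths from $e$ to $f_k$ on $[0,1]$ and $d(f_k,f_0)\to0$, then their velocities $u_k$ converge to $v$ in $C([0,1];L^2)$.
\end{lemma}

\begin{proof}
All norms and unmarked inner products below are in $L^2$. We have $\|u_k\|=d(e,f_k)\to\|v\|$. Let $\bar u$ be a weak limit of a subsequence of $u_k(1)$. Let $w$ be a smooth divergence-free field tangent to $\partial M$, with flow $\Phi_\lambda$. By \eqref{eq:euler} we have $\frac d{dt}\langle u_k,w\rangle=\langle u_k,\nabla_{u_k}w\rangle$. Expanding the action of the path $t\mapsto\Phi_{\lambda t}\eta_k(t)$ therefore gives
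\[
d(e,\Phi_\lambda f_k)^2\le\|u_k\|^2+2\lambda\int_0^1\frac d{dt}\big(t\langle u_k,w\rangle\big)\,dt+C\lambda^2
\]
for small $\lambda>0$, with $C$ independent of $k$. In the limit,
\[
d(e,\Phi_\lambda f_0)^2\le\|v\|^2+2\lambda\langle\bar u,w\rangle+C\lambda^2 .
\]
On the other hand, $d(e,\eta_0(1+\lambda))=(1+\lambda)\|v\|$. The path $\tau\mapsto\Phi_{\lambda-\tau}\eta_0(1+\tau)$, $0\le\tau\le\lambda$, joins $\Phi_\lambda f_0$ to $\eta_0(1+\lambda)$ and has length $\lambda\|v(1)-w\|+o(\lambda)$. Hence
\[
d(e,\Phi_\lambda f_0)\ge(1+\lambda)\|v\|-\lambda\|v(1)-w\|-o(\lambda).
\]
Comparing first-order terms, we get $\langle\bar u,w\rangle\ge\|v\|(\|v\|-\|v(1)-w\|)$. Letting $w\to v(1)$ gives $\langle\bar u,v(1)\rangle\ge\|v\|^2$. Since $\|u_k\|\to\|v\|$, it follows that $u_k(1)\to v(1)$ strongly. The energy inequality $|\frac d{dt}\|u_k-v\|^2|\le2\|\nabla v\|_\infty\|u_k-v\|^2$ completes the proof.
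\end{proof}

\section{Proof of Theorem 1: The Twist}\label{sec:twist}

We now construct the targets. Let $Q=(-1,1)^n$, with the Euclidean metric and frame.

\begin{lemma}\label{lem:twist}
There are disjoint closed balls $V_1,V_2\subset Q$ with the following property. For each $\delta>0$ there is a smooth compactly supported volume-preserving isotopy $\xi$ of $Q$, starting at $e$ and with $A(\xi)<\delta$, such that $\xi(1)$ is the identity on $V_1\cup V_2$ and $[\xi]$ equals $+1$ on one ball and $-1$ on the other.
\end{lemma}

\begin{proof}
First let $n=3$. Let $\mathsf R_\theta$ be the rotation through the angle $\theta$ about the third axis, and put
\[
g(x)=\mathsf R_{2\pi\lambda(|x|)}\,x .
\]
Here $\lambda$ is smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac12+\epsilon,\infty)$, with $\epsilon<\frac18$. Take $V_1$ inside $\{|x|<\frac12\}$ and $V_2$ inside $\{\frac58<|x|<\frac78\}$. The map $g$ preserves volume and is the identity off the shell $\frac12\le|x|\le\frac12+\epsilon$. For the isotopy $\mathsf R_{2\pi t\lambda(|x|)}x$ the lift of $Dg$ is $-1$ on $V_1$ and $+1$ on $V_2$. By \eqref{eq:lift}, every isotopy from $e$ to $g$ gives opposite signs on the two balls. Since $\|g-e\|_{L^2}\to0$ as $\epsilon\to0$, Proposition~\ref{prop:Sh} provides such an isotopy with action less than $\delta/2$. Let $w$ be its velocity.

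It remains to cut off $w$ near $\partial Q$. The trajectories issuing from $V_1\cup V_2$ stay in the interior of a smaller closed cube $Q'\subset Q$. Let $\chi_\tau$ be a product of one-dimensional cutoffs, compactly supported in $Q$ and equal to $1$ outside the collar of width $\tau$, with derivatives $O(1/\tau)$. Since $w$ is tangent to each face, $w\cdot\nabla\chi_\tau$ is bounded uniformly in $\tau$. It has mean zero and is supported in the collar, so it tends to zero in $L^2$.

Bogovskii's operator on the connected Lipschitz domain $Q\setminus Q'$ \cite[\S III.3]{Galdi} gives smooth fields $b_\tau$, compactly supported in that domain, with $\diver b_\tau=w\cdot\nabla\chi_\tau$ and $b_\tau\to0$ in $L^2$. The divergence-free field $\chi_\tau w-b_\tau$ agrees with $w$ on $Q'$. For small $\tau$ its flow has the required properties.

If $n>3$, multiply this velocity field by a fixed cutoff in the remaining variables, equal to $1$ near the origin. The conclusion persists because $\pi_1SO(3)\to\pi_1SO(n)$ is an isomorphism.
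\end{proof}

Every ball in $M$ contains an interior chart in which $\mu$ is Lebesgue measure. For small $\varepsilon$ we transplant $\varepsilon\xi(t,x/\varepsilon)$ into this chart and extend it by the identity. We keep the notation $\xi$, $V_1$, $V_2$ for the rescaled objects and put $h=\xi(1)$. Then
\begin{equation}\label{eq:cheap}
d(e,h)^2\le C\delta\varepsilon^{n+2},
\end{equation}
where $C$ depends only on the chart. The change from the coordinate frame to $e_1,\dots,e_n$ lifts to the double cover over the cube, so it does not affect the signs of $[\xi]$ on $V_1$ and $V_2$.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
In this proof the constants $C$ are independent of $\delta$ and $\varepsilon$. The symbol $o(1)$ denotes quantities that tend to zero as $f\to h$ in $\D^\sigma$, with $\delta$ and $\varepsilon$ fixed.

Suppose that $f$ is close to $h$ and is the endpoint of a shortest path $\eta$ in $\D^s$. Then $Df$ is uniformly close to $Dh$, so $[\eta]$ is uniformly close to $[\xi]$ or to $-[\xi]$. In either case
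\begin{equation}\label{eq:minus}
[\eta]=-1+o(1)\quad\text{on one of the balls }V_1,V_2 .
\end{equation}
Call this ball $V$. Choose $\phi$ supported in $V$ and equal to $1$ on the concentric ball of half the radius, with $|\nabla^k\phi|\le C\varepsilon^{-k}$ for $k\le2$. Set
\[
X_j(t)=\phi e_j+t\big(f_*(\phi e_j)-\phi e_j\big).
\]
Since $h$ is the identity on $V$, we have $X_j=\phi e_j+o(1)$ in $\mathcal X$. As in the example, $\sum_j\diver(\phi e_j\otimes\phi e_j)=\nabla\phi^2$, so that \eqref{eq:E} gives
\[
\sum_j\mathcal E(u,\phi e_j)\le C\varepsilon^{-2}\|u\|_{L^2}^2 .
\]
Moreover $\|u\|_{L^2}=d(e,h)+o(1)$. Let $\iota(a)$ be the sum over $j$ of the integrands in Lemma~\ref{lem:int} for the fields $X_j$. That lemma and \eqref{eq:cheap} yield, for $f$ close enough to $h$,
\[
\int_M\Big(\iota(a)+\varepsilon^{-2}\int_0^1|\dot\eta(t,a)|^2\,dt\Big)\,d\mu(a)\le C\delta\varepsilon^n .
\]
The integrand is nonnegative by Proposition~\ref{prop:index}. It is therefore at most $C\delta$ at some point $a$ of the ball concentric with $V$ and of a quarter of its radius.

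The trajectory of $a$ has length at most $C\varepsilon\sqrt\delta$. If $\delta$ is small, it stays in the region where $\phi=1$. Along it we have $X_j=e_j+o(1)$ and $|X_j'|\le C|\dot\eta|+o(1)(1+|\dot\eta|)$, and hence
\[
\|G-\Id\|_{L^\infty}+\|\Omega\|_{L^2}+\iota(a)\le C\sqrt\delta+o(1).
\]
Now fix $\delta$ small, independently of $\varepsilon$, and apply Lemma~\ref{lem:point} with $G_0=\Id$ and $\Omega_0=0$. For $f$ close enough to $h$ it gives $|D\eta(t,a)-\Id|<\frac12$ for all $t$. Thus $[\eta](a)$ lies in the sheet through $+1$ over this ball of matrices, contradicting \eqref{eq:minus}. So $\mathcal N^s$ contains a neighbourhood of $h$ in $\D^\sigma$.

Finally, with $\delta$ fixed, $Dh$ is bounded uniformly in $\varepsilon$ and $h$ is supported in a set of diameter $O(\varepsilon)$. Hence $h\to e$ in $W^{1,r}$ as $\varepsilon\to0$, for every $r<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
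Here we take $\sigma=s$. Let $\eta_0$, $v$ and $f_0$ be as in Lemma~\ref{lem:conv}. Fix any ball in $M$ and a scale $\varepsilon$. Let $\xi_k$ be the isotopies above with $\delta=1/k$, supported in this ball, and put $h_k=\xi_k(1)$. We claim that
\begin{equation}\label{eq:claim}
h_kf_0\text{ is an interior point of }\mathcal N^s\text{ for all large }k .
\end{equation}
This implies (ii). Indeed, an element of $\D^s$ outside the interior of $\mathcal N^s$ is an $H^s$ limit of endpoints of shortest paths. It is then also a limit of points lying strictly before the end of a shortest path. After rescaling time, such a point may serve as $f_0$, and the uniform distance from $h_kf_0$ to $f_0$ is at most the diameter of the ball.

To prove \eqref{eq:claim}, put $U_i=f_0^{-1}(V_i)$. Choose smooth fields $X_1(0),\dots,X_n(0)$, supported in the interior of $U_1\cup U_2$, which form a frame on a nonempty open subset of each $U_i$. Let $X_j(t)=\eta_0(t)_*X_j(0)$. Then $X_j\in\mathcal X$, and $\mathcal E(v,X_j)=0$ by Lemma~\ref{lem:int}. Also $h_{k*}X_j(1)=X_j(1)$ for all $k$.

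Suppose that \eqref{eq:claim} fails. For infinitely many $k$ there are then shortest paths $\eta_k$ whose endpoints $f_k$ are as close to $h_kf_0$ in $H^s$ as we please. By right-invariance $d(h_kf_0,f_0)=d(h_k,e)\to0$. We may therefore arrange that
\[
d(f_k,f_0)\to0,\qquad f_{k*}X_j(0)\to X_j(1)\ \text{ in }H^{s-1}.
\]
The path $\xi_k(t)\eta_0(t)$, $0\le t\le1$, ends at $h_kf_0$. Its lift equals $[\eta_0]$ on one of the sets $U_i$ and $-[\eta_0]$ on the other, where $[\eta_0]$ refers to the interval $[0,1]$. We can choose $f_k$ so that $[\eta_k]$ is uniformly as close as we please to this lift or to its negative. After passing to a subsequence and renumbering the sets, we may thus also assume that
\begin{equation}\label{eq:wrong}
[\eta_k]\to-[\eta_0]\quad\text{uniformly on }U_1 .
\end{equation}

Set $X_j^k(t)=X_j(t)+t\big(f_{k*}X_j(0)-X_j(1)\big)$. Then $X_j^k\to X_j$ in $\mathcal X$, and $u_k\to v$ in $C([0,1];L^2)$ by Lemma~\ref{lem:conv}. Define $\iota_k$ from $\eta_k$ and the fields $X_j^k$ as before. Lemma~\ref{lem:int} and the continuity of $\mathcal E$ give
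\[
\int_M\Big(\iota_k(a)+\int_0^1|u_k-v|^2\big(t,\eta_k(t,a)\big)\,dt\Big)\,d\mu(a)\to0 .
\]
The integrand is nonnegative, so along a subsequence it tends to zero almost everywhere. Fix a point $a\in U_1$ where it does so and where the $X_j(0)$ form a frame. Since $v$ is Lipschitz, Gronwall's inequality shows that $\eta_k(\cdot,a)\to\eta_0(\cdot,a)$ uniformly, with convergence of the velocities in $L^2(0,1)$. Hence the matrices $G$ and $\Omega$ of the frames $X^k$ converge, in $L^\infty$ and $L^2$ respectively, to the matrices $G_0$ and $\Omega_0$ of the Jacobi frame $X$ along $\eta_0(\cdot,a)$.

The corresponding form $q_0$ is coercive on $H^1_0(0,1)$. To see this, note that it is nonnegative on $H^1_0(0,T)$ by Proposition~\ref{prop:index}, and that it is a compact perturbation of a coercive form. If it were not coercive on $H^1_0(0,1)$, it would have a nonzero null vector $y$ there. Extended by zero, $y$ would minimize $q_0$ on $H^1_0(0,T)$ and so would solve $G_0\dot y+\Omega_0y=\text{const}$. Since $y$ vanishes on $[1,T]$, this forces $y=0$.

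We can now apply Lemma~\ref{lem:point}. It shows that the matrices $D\eta_k(t,a)$ converge to $D\eta_0(t,a)$ uniformly for $t\in[0,1]$. Consequently $[\eta_k](a)\to[\eta_0](a)$, which contradicts \eqref{eq:wrong}. This proves \eqref{eq:claim} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
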